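\documentclass[a4paper,12pt]{amsart}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage{enumerate,url,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}

\title{Cohomology jump loci for infinite coverings of complex spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By Grauert's semicontinuity theorem, the cohomology of a proper flat family of coherent sheaves jumps along analytic subsets of the base. Campana--Demailly and Eyssidieux attached to a coherent sheaf and an infinite Galois covering $L^2$ cohomology groups, whose dimensions are real numbers. We prove that these dimensions also jump along analytic subsets, with no hypothesis on the group or on the singularities. The proof expresses them through Lelong numbers. As an application, we extend the structure theorem of Green--Lazarsfeld, and its version for vector bundles, to unitary local systems of Hilbert modules over a finite von Neumann algebra.
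\end{abstract}

\maketitle

\section{Introduction}

Let $f:X\to S$ be a proper holomorphic map of complex spaces, and let $\cF$ be a coherent sheaf on $X$ which is flat over $S$. Write $\cF_s$ for its restriction to the fiber $X_s$. The study of cohomology jump loci rests on the following theorem (\cite{g}, see also \cite[Chapter III]{bs}).

\begin{thm}[Grauert]\label{grauert}
For all integers $q$ and $k$, the set of points $s$ with $\dim H^q(X_s,\cF_s)\geq k$ is a closed analytic subset of $S$.
\end{thm}

Now let $\widetilde X\to X$ be a Galois covering with a countable group $\Gamma$. The square integrable sections of $\cF_s$ over the induced covering $\widetilde X_s$ form a Hilbert space, whose size is measured by its von Neumann dimension. This point of view is due to Atiyah \cite{a}. Since the work of Gromov \cite{gr} and Koll\'ar \cite{k}, it has been a basic tool for varieties with infinite fundamental group. In \cite{cd} and \cite{e} it was developed into a cohomology theory $H^q_{(2)}$ for arbitrary coherent sheaves on complex spaces. We denote the von Neumann dimensions of these groups by $h^q_{(2)}$.

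\begin{thm}[Campana--Demailly, Eyssidieux]
The numbers $h^q_{(2)}(\widetilde X_s,\cF_s)$ are finite, and their alternating sum is $\chi(X_s,\cF_s)$.
\end{thm}

Thus the finiteness theorem and the Riemann--Roch theorem have $L^2$ versions. So do the usual vanishing theorems \cite{cd}. As far as we know, the $L^2$ version of Theorem \ref{grauert} has remained open, even for a family of line bundles on a fixed projective manifold. Our main theorem, proved in the third section, establishes it in general.

\begin{thm}\label{main}
For every integer $q$ and every real number $c$, the set
$$\Sigma^q_c=\{s\in S\mid h^q_{(2)}(\widetilde X_s,\cF_s)\geq c\}$$
is a closed analytic subset of $S$.
\end{thm}

\begin{remark}
We prove the theorem for cohomology with coefficients in any local system $\VV$ of Hilbert modules of finite dimension over a finite von Neumann algebra. A covering corresponds to a local system with fiber $\ell^2\Gamma$. We write $h^q(X_s,\cF_s;\VV)$ for the dimension in this generality.
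\end{remark}

The theorem describes how the real valued function $h(s)=h^q_{(2)}(\widetilde X_s,\cF_s)$ can vary. In particular, it never varies continuously without being locally constant.

\begin{corollary}\label{values}
If $S$ is irreducible, then $h$ attains its infimum, and does so outside a countable union of proper analytic subsets. For any $S$, the values of $h$ on a compact subset contain no infinite strictly increasing sequence. Hence $h$ takes only countably many values.
\end{corollary}

It also produces $L^2$ holomorphic forms on all members of a family from their existence on some of them.

\begin{corollary}\label{forms}
Let $X\to S$ be a smooth family of compact connected complex manifolds over a disc, and fix $p$ and $m$. If the universal coverings of uncountably many fibers carry a nonzero $L^2$ holomorphic section of $(\Omega^p)^{\otimes m}$, then so does the universal covering of every fiber.
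\end{corollary}

Once the jump loci are known to be analytic, one can ask for their structure. Let $X$ be a compact K\"ahler manifold, and let $\mathcal M$ be the reduced moduli space of stable bundles of rank $r$ with vanishing Chern classes. Nadel \cite{n} identified the germ of $\mathcal M$ at a point $E$ with the germ of a quadratic cone $C\subset H^1(X,\End E)$. Put
$$\Sigma^{p,q}_c(\VV)=\{E\in\mathcal M\mid h^q(X,\Omega^p_X\otimes E;\VV)\geq c\}.$$
In the last section we prove the following.

\begin{thm}\label{linear}
Assume that $\VV$ is unitary.
\begin{enumerate}[\rm(i)]
\item At every $E\in\mathcal M$, the germ of $\Sigma^{p,q}_c(\VV)$ corresponds to the germ of a subcone of $C$. If $c=h^q(X,\Omega^p_X\otimes E;\VV)$, this subcone is the intersection of $C$ with a linear subspace.
\item For $r=1$, the set $\Sigma^{p,q}_c(\VV)\cap\Pic^0(X)$ is a finite union of translates of subtori.
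\end{enumerate}
\end{thm}

For ordinary cohomology, (ii) is the theorem of Green and Lazarsfeld \cite{gl}, and (i) is due to Wang \cite{w} and Budur--Wang \cite{bw}, who also determine the non-reduced structure. Here we consider the loci only as sets.

In the classical case the cohomology of the fibers is computed by a complex of vector bundles of finite rank, and the jump loci are cut out by minors. No such description can exist for $L^2$ cohomology: in Example \ref{lamp} the base is a curve and the jumps are dense in a real interval. We replace the minors by Fuglede--Kadison determinants. Their logarithms are plurisubharmonic, and the dimension of a kernel turns out to be a minimum of Lelong numbers of such functions. Siu's theorem \cite{s} then gives analyticity. To reach this situation, we construct a complex of Hilbert modules with a compact operator, both holomorphic in $s$, from which the cohomology of every fiber can be read off.

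Some weaker statements were known. For vector bundles on a smooth family, upper semicontinuity in the Euclidean topology follows from the weak continuity of spectral measures, as in Kazhdan's inequality. It says only that $\Sigma^q_c$ is closed. For matrices over the group ring of a sofic group, the approximation theorem of Jaikin-Zapirain \cite{j} shows that the von Neumann rank can only drop under algebraic specialization, see \cite{bj}. That argument needs both soficity and finitely supported coefficients, and we have neither. The subharmonicity of the determinant is due to Brown \cite{br}, and Craig and Simon \cite{cs} used subharmonicity to control spectral measures. The smoothing of cochains in the third section follows the proofs of the direct image theorem in \cite{fk} and \cite{kv}; ideas of \cite{fk} were adapted to a single covering in \cite{e}. Koszul complexes depending on a parameter were used for the direct image theorem by Levy \cite{le}.

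All complex spaces are Hausdorff and second countable, and all Hilbert spaces are separable. We fix a von Neumann algebra $M$ with a faithful normal tracial state. Analytic subsets are closed. We use freely that an arbitrary intersection of analytic subsets is analytic.

\section{Jump loci in families of operators}

We begin with the abstract part of the argument. A \textbf{Hilbert module} is a Hilbert space with a normal right action of $M$, and a \textbf{morphism} is a bounded $M$-linear map. We refer to \cite[Chapters 1 and 9]{l} for the von Neumann dimension $\dim E\in[0,\infty]$, which is the only notion of dimension used for Hilbert modules below. It is additive, it vanishes only for $E=0$, and it is continuous along decreasing sequences of submodules of finite dimension. By polar decomposition, the closure of the image of a morphism is isomorphic to the orthogonal complement of its kernel.

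A morphism has \textbf{finite rank} if the closure of its image has finite dimension. It is \textbf{$M$-compact} if it is a norm limit of morphisms of finite rank. Both classes are stable under composition with arbitrary morphisms.

If $\dim E<\infty$, the endomorphisms of $E$ form a finite von Neumann algebra, with a trace $\tr$ that assigns to each projection the dimension of its image. The determinant of Fuglede and Kadison \cite{fuk} is defined by
$$\log\det T=\lim_{\varepsilon\downarrow0}\tfrac12\tr\log(T^*T+\varepsilon)\in[-\infty,\infty).$$
It is multiplicative, and $\det T\leq\|T\|^{\dim E}$.

Let $S$ be a complex space. Suppose we are given Hilbert modules and morphisms
\begin{equation}\label{data}
H^{q-1}\stackrel{d_s}{\longrightarrow}H^q\stackrel{d_s}{\longrightarrow}H^{q+1},\qquad P_s:H^q\to H^q,
\end{equation}
holomorphic in $s\in S$ for the operator norm, with $d_s^2=0$. Denote by $B_s\subset Z_s\subset H^q$ the coboundaries and the cocycles. We assume that each $P_s$ is $M$-compact and maps $Z_s$ to itself. Put
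$$N_s=(1-P_s)Z_s+B_s,\qquad h(s)=\dim Z_s/\overline{N_s}.$$

\begin{prop}\label{abstract}
The number $h(s)$ is finite, and for every real $c$ the set $\{s\in S\mid h(s)\geq c\}$ is analytic.
\end{prop}

We may assume $c>0$. We may also assume that $S$ is a manifold. Indeed, the question is local, and locally there is a proper surjective map $S'\to S$ from a manifold, by resolution of singularities. A subset of $S$ whose preimage in $S'$ is analytic is itself analytic, by Remmert's proper mapping theorem.

The proof needs two lemmas. The first one takes the place of the determinantal ideals. Recall that the Lelong number of a plurisubharmonic function $u$ at $x$ is
$$\nu(u,x)=\liminf_{y\to x}\frac{u(y)}{\log|y-x|}.$$
Siu's theorem \cite{s} states that $\{x\mid\nu(u,x)\geq c\}$ is analytic for every $c>0$, if $u$ is not identically $-\infty$ on any connected component.

\begin{lemma}\label{lelong}
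Let $A_s:E\to E'$ be a holomorphic family of morphisms over a manifold $S$, with $\dim E<\infty$. Then $\{s\mid\dim\ker A_s\geq c\}$ is analytic.
\end{lemma}

\begin{proof}
Let $T$ be an endomorphism of $E$ depending holomorphically on one variable $z$, with derivative $T'$, and let $G=T^*T+\varepsilon$. Then
$$\frac{\partial^2}{\partial z\,\partial\bar z}\tr\log G=\tr\big(G^{-1}T'^*(1-TG^{-1}T^*)T'\big)\geq0,$$
because $TG^{-1}T^*\leq1$. Therefore, for each $t\in S$, the function
$$u_t(s,w)=\log\det(A_t^*A_s+w)$$
is a decreasing limit of smooth plurisubharmonic functions on $S\times\CC$. It is finite for fixed $s$ and large $w$, so Siu's theorem applies to it. We claim that
\begin{equation}\label{min}
\nu(u_t,(s,0))\geq\dim\ker A_s,\quad\text{with equality when } s=t.
\end{equation}

Let $e$ be the projection onto $\ker A_s$, and let $k=\dim\ker A_s$. Take $(s',w)$ at a small distance $\rho>0$ from $(s,0)$, and put $T=A_t^*A_{s'}+w$. Then $\|T\|\leq b$ and $\|Te\|\leq b\rho$, with $b$ independent of $(s',w)$. Hence
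$$\rho^{-k}\det T=\det\big(T(\rho^{-1}e+1-e)\big)\leq(2b)^{\dim E}.$$
So $u_t\leq k\log\rho+O(1)$ near $(s,0)$, which is the inequality in (\ref{min}).

Next let $\mu$ be the spectral measure of $A_t^*A_t$ with respect to the trace. It is a finite measure with compact support in $[0,\infty)$. By dominated convergence,
$$\nu(u_t,(t,0))\leq\lim_{w\downarrow0}\int\frac{\log(\lambda+w)}{\log w}\,d\mu(\lambda)=\mu(\{0\})=\dim\ker A_t.$$
This proves (\ref{min}). It follows that
$$\{s\mid\dim\ker A_s\geq c\}=\bigcap_{t\in S}\{s\mid\nu(u_t,(s,0))\geq c\},$$
and each set on the right is analytic.
\end{proof}

The second lemma is the Fredholm alternative of Breuer \cite{bre}. We recall its proof.

\begin{lemma}\label{index}
Let $P$ be an $M$-compact endomorphism of a Hilbert module $Z$. Then $\ker(1-P)$ and $Z/\overline{(1-P)Z}$ are isomorphic and have finite dimension.
\end{lemma}

\begin{proof}
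Write $P=F+R$, with $F$ of finite rank and $\|R\|<1$. Then $1-P=(1-R)(1-G)$, where $G=(1-R)^{-1}F$ has finite rank. So it suffices to treat $1-G$. This operator preserves the module $E=\overline{\im G+\im G^*}$, which has finite dimension, and it is the identity on $E^\perp$. In the finite von Neumann algebra $\End(E)$ the left and right supports of $1-G$ are equivalent projections. Hence so are their complements.
\end{proof}

\begin{proof}[Proof of Proposition \ref{abstract}]
For a morphism $\Lambda:H^q\to H^{q-1}$ of finite rank, put
$$Q^\Lambda_s=1-P_s-d_s\Lambda,\qquad k_\Lambda(s)=\dim(Z_s\cap\ker Q^\Lambda_s).$$
We will show that $h(s)=\min_\Lambda k_\Lambda(s)<\infty$, and that each set $\{k_\Lambda\geq c\}$ is analytic. The proposition then follows by taking the intersection over all $\Lambda$.

First, $Q^\Lambda_s$ maps $Z_s$ into $N_s$. Applying Lemma \ref{index} on $Z_s$, we obtain
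$$h(s)\leq\dim Z_s/\overline{Q^\Lambda_sZ_s}=k_\Lambda(s)<\infty.$$

Next, fix $s$. We construct a $\Lambda$ for which equality holds. Let $K=Z_s\cap\ker(1-P_s)$, and let $K'$ be the orthogonal complement of $(1-P_s)Z_s$ in $Z_s$. Lemma \ref{index} gives an isomorphism $\iota:K\to K'$. Let
$$T=\pr_{K'}\circ\, d_s:H^{q-1}\to K',\qquad\Lambda=T^*\circ\iota\circ\pr_K,$$
where $\pr$ denotes orthogonal projection. The kernel of $T^*$ is the orthogonal complement of $N_s$ in $Z_s$, so it has dimension $h(s)$. Suppose $z\in Z_s$ and $Q_s^\Lambda z=0$. Projecting this equation to $K'$ gives $TT^*\iota\pr_Kz=0$. Hence $\Lambda z=0$, and then $(1-P_s)z=0$. Thus $z\in K$ and $\iota z\in\ker T^*$. This shows $k_\Lambda(s)\leq h(s)$.

Finally, fix $\Lambda$. On a small neighborhood of any point of $S$ we can write $P_s+d_s\Lambda=F+R_s$, where $F$ has finite rank and does not depend on $s$, and $\|R_s\|<1$. Put $J_s=(1-R_s)^{-1}$ and $E=\overline{\im F}$. A vector $x=J_sy$ lies in $\ker Q_s^\Lambda$ if and only if $y=FJ_sy$, and this forces $y\in E$. So $Z_s\cap\ker Q^\Lambda_s$ is isomorphic to the kernel of
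$$A_s:E\to E\oplus H^{q+1},\qquad A_sy=(y-FJ_sy,\ d_sJ_sy).$$
The family $A_s$ is holomorphic, and Lemma \ref{lelong} applies.
\end{proof}

\section{$L^2$ cohomology in families of coherent sheaves}

Let $X$ be a complex space. Let $\VV$ be a local system on $X$ whose fiber is a Hilbert module $W$ of finite dimension, and whose transition maps are morphisms. We call $\VV$ \textbf{unitary} if they are unitary.

For a coherent sheaf $\cF$ and an open set $U$, the space $\cF(U)$ is a nuclear Fr\'echet space. We define a sheaf $\cF(\VV)$ by
$$\cF(\VV)(U)=\cF(U)\hot W$$
on the open sets where $\VV$ is trivialized. The functor $\hot W$ preserves exact sequences of nuclear Fr\'echet spaces. Consequently $\cF\mapsto\cF(\VV)$ is exact, and $\cF(\VV)$ has no higher cohomology on a Stein open set on which $\VV$ is trivial. See \cite{bu}, and also \cite[2.6 and 3.6]{cd}, which applies here because $W$ is separable. For a Galois covering, we take for $M$ the von Neumann algebra of $\Gamma$ and $W=\ell^2\Gamma$. Then $\cF(\VV)$ is the $L^2$ direct image of \cite{cd} and \cite{e}, and $H^q(X,\cF(\VV))=H^q_{(2)}(\widetilde X,\cF)$.

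The group $H^q(X,\cF(\VV))$ gets a topology from the \v Cech complex of a Stein covering. The choice of covering does not matter, since a continuous quasi-isomorphism between complexes of Fr\'echet spaces induces homeomorphisms on cohomology \cite[3.9]{cd}. For compact $X$, the largest Hausdorff quotient of $H^q(X,\cF(\VV))$ is isomorphic to a Hilbert module of finite dimension. This follows from the next proposition, with $S$ a point, together with Proposition \ref{abstract}. We denote this dimension by $h^q(X,\cF;\VV)$. For a covering it is $h^q_{(2)}(\widetilde X,\cF)$.

\begin{prop}\label{model}
Let $f:X\to S$ be proper, with $S$ a manifold, and let $\cF$ be coherent and flat over $S$. Fix $q$. On a neighborhood of any point of $S$ there are data as in \textup{(\ref{data})} such that, for every $s$ in this neighborhood,
$$H^q(X_s,\cF_s(\VV))\cong Z_s/N_s$$
as topological $M$-modules.
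\end{prop}

We prepare the proof with three lemmas.

\begin{lemma}\label{factor}
Let $U'\Subset U$ be open sets on which $\VV$ is trivial. The restriction map factors as a composition of continuous $M$-linear maps
$$\cF(\VV)(U)\to E\to E\to\cF(\VV)(U'),$$
where $E$ is a Hilbert module and the middle map is $M$-compact.
\end{lemma}

\begin{proof}
The restriction $\cF(U)\to\cF(U')$ is nuclear (see \cite{kv}). So it has the form $x\mapsto\sum\lambda_na_n(x)y_n$, where the linear forms $a_n$ are equicontinuous, the $y_n$ are bounded, $\lambda_n>0$ and $\sum\lambda_n<\infty$. Write $\lambda_n=\mu_n^2\varepsilon_n$, with $\sum\mu_n^2<\infty$ and $\varepsilon_n\to0$. This factors the restriction through the compact diagonal operator $(\varepsilon_n)$ on $\ell^2$. Now tensor with $W$, and let $E$ be the Hilbert tensor product of $\ell^2$ and $W$. The outer maps remain continuous, because the projective and injective tensor products agree for nuclear spaces.
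\end{proof}

We may assume that $S$ is a polydisc in $\CC^m$, that the given point is $0$, and that $X_0$ is not empty. Write $f=(f_1,\ldots,f_m)$. Choose finitely many open sets $U_i\subset X$ on which $\VV$ is trivial, each with a closed embedding into a unit polydisc. Let $U_i^r\subset U_i$ be the preimage of the polydisc of radius $r$. Since $f$ is proper, after shrinking $S$ to a smaller polydisc $D_0$ we can arrange that the sets $U_i^{1/2}$ cover $f^{-1}(D_0)$.

For $s\in D_0$, consider the Koszul complex of $\cF(\VV)$ with respect to the functions $f_1-s_1,\ldots,f_m-s_m$, placed in degrees $-m,\ldots,0$. For $1/2\leq r\leq1$, let $(C_r^\bullet,d_s)$ be the total complex of its alternating \v Cech complex for the family $\{U_i^r\}$. This is a bounded complex of Fr\'echet spaces. Its terms do not depend on $s$, and $d_s$ is an affine function of $s$.

By flatness, the Koszul complex is a resolution of $\cF_s(\VV)$. Hence $(C^\bullet_r,d_s)$ has a continuous quasi-isomorphism to the \v Cech complex of $\cF_s(\VV)$, and we get topological isomorphisms
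\begin{equation}\label{fiber}
H^q(C_r^\bullet,d_s)\cong H^q(X_s,\cF_s(\VV)).
\end{equation}
They are compatible with the restriction maps, which we denote by $x\mapsto x|$.

For a polydisc $D\subset D_0$ centered at $0$, let $\cO(D,C^\bullet_r)$ be the complex of holomorphic maps from $D$ to $C_r^\bullet$, with the differential $(dx)(s)=d_s(x(s))$.

\begin{lemma}\label{qis}
For $1/2\leq r'\leq r\leq1$, the restriction $\cO(D,C^\bullet_r)\to\cO(D,C^\bullet_{r'})$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the pull-back of $\cF$ to $X\times D$. For Stein $U$ we have $\mathcal G(U\times D)=\cF(U)\hot\cO(D)$. So $\cO(D,C_r^\bullet)$ is the total \v Cech complex, for the family $\{U^r_i\times D\}$, of the Koszul complex $\mathcal K$ of $\mathcal G(\VV)$ with respect to the functions $f_j(x)-s_j$. The complex $\mathcal K$ is exact outside the closed set $\{f(x)=s\}$, and this set is covered by $\{U_i^{r'}\times D\}$. Therefore both complexes compute the hypercohomology of $\mathcal K$ on $X\times D$.
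\end{proof}

Call $\ell=(r,r',D)$ a \textbf{level} if $3/4<r\leq1$ and $1/2<r'\leq2/3$. A level $(r_1,r_1',D_1)$ is \textbf{smaller} than $\ell$ if $r_1<r$, $r_1'<r'$ and $D_1\Subset D$. By Lemma \ref{qis}, the complex
$$G_\ell^j=\cO(D,C^j_r)\oplus\cO(D,C^{j-1}_{r'}),\qquad\delta(x,y)=(dx,\ x|-dy),$$
is exact. We need to solve equations in it linearly and compatibly with the action of $M$.

\begin{lemma}\label{lift}
Let $H$ be a Hilbert module, and let $\Phi:H\to G^{j+1}_\ell$ be continuous and $M$-linear, with $\delta\Phi=0$. For every smaller level $\ell_1$ there is a continuous $M$-linear map $\Psi:H\to G^j_{\ell_1}$ with $\delta\Psi=\Phi|$.
\end{lemma}

\begin{proof}
By Lemma \ref{factor} on $X\times D$, the restriction $G^j_\ell\to G^j_{\ell_1}$ factors through a map $b:E\to G^j_{\ell_1}$ from a Hilbert module. Let $x\in H$. Since $G_\ell^\bullet$ is exact, there is $e\in E$ with $\delta b(e)=\Phi(x)|$. Exactly one such vector $e(x)$ is orthogonal to the closed submodule $\ker\delta b$. The map $x\mapsto e(x)$ is $M$-linear and has closed graph, so it is bounded. Take $\Psi(x)=b(e(x))$.
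\end{proof}

\begin{proof}[Proof of Proposition \ref{model}]
First, we construct the complex. For the finitely many relevant degrees $j$, choose strictly decreasing radii $\rho_j\in(2/3,3/4)$. By Lemma \ref{factor}, the restriction maps factor through Hilbert modules,
$$C^j_{\rho_j}\stackrel{a^j}{\longrightarrow}H^j\stackrel{b^j}{\longrightarrow}C^j_{\rho_{j+1}}.$$
Define $d_s:H^j\to H^{j+1}$ as $a^{j+1}d_sb^j$. It is bounded and affine in $s$. Since $b^ja^j$ is a restriction map, $d_s^2=0$. For the same reason, $a^j$ and $b^j$, composed with restrictions, give chain maps
$$(C^\bullet_{3/4},d_s)\stackrel{\alpha}{\longrightarrow}(H^\bullet,d_s)\stackrel{\beta}{\longrightarrow}(C^\bullet_{2/3},d_s),$$
whose composition is the restriction. By (\ref{fiber}), $\beta$ induces a continuous map
$$\pi_s:Z_s\to H^q(X_s,\cF_s(\VV)).$$
The map $\pi_s\alpha$, defined on the cocycles of $C^q_{3/4}$, is a topological quotient map. Hence so is $\pi_s$. It remains to find $P_s$ with $\ker\pi_s=N_s$.

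Next, we construct a level $\ell=(r,r',D)$ and, for $j\geq q$, continuous $M$-linear maps $(T^j,L^j):H^j\to G^j_\ell$ whose values at each $s\in D$ satisfy
\begin{equation}\label{smooth}
d_sT^j_s=T_s^{j+1}d_s,\qquad T^j_s|-\beta|=d_sL^j_s+L^{j+1}_sd_s.
\end{equation}
We use descending induction on $j$. For large $j$ we have $H^j=0$ and there is nothing to do. Suppose the maps are constructed in degrees greater than $j$. Define $\Phi:H^j\to G^{j+1}_\ell$ by
$$\Phi(x)(s)=\big(T^{j+1}_sd_sx,\ \beta x|+L_s^{j+1}d_sx\big).$$
This is holomorphic in $s$ and continuous in $x$, because $d_s$ is affine in $s$. The equations (\ref{smooth}) in degree $j+1$, applied to $d_sx$, show that $\delta\Phi=0$. After passing to a smaller level, Lemma \ref{lift} gives $(T^j,L^j)$ with $\delta(T^j,L^j)=\Phi$. This is (\ref{smooth}) in degree $j$.

Finally, define $P_s:H^q\to H^q$ by $P_sx=\alpha(T^q_sx|)$. Here we restrict from radius $r$ to the smaller radius $3/4$, so $P_s$ is $M$-compact by Lemma \ref{factor}. For each $x$ the map $s\mapsto P_sx$ is holomorphic. By the uniform boundedness principle and Cauchy's formula, $P_s$ is holomorphic in norm.

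Let $z\in Z_s$. By (\ref{smooth}), $T^q_sz$ is a cocycle and its class is $\pi_s(z)$. Hence $P_sz\in Z_s$ and $\pi_s(P_sz)=\pi_s(z)$. Since $\pi_s$ also vanishes on $B_s$, we get $N_s\subset\ker\pi_s$. Conversely, suppose $\pi_s(z)=0$. Then $T_s^qz$ is a coboundary by (\ref{fiber}), so $P_sz\in B_s$. Thus $z=(1-P_s)z+P_sz\in N_s$.
\end{proof}

We can now prove the main theorem and its corollaries, for any $\VV$.

\begin{proof}[Proof of Theorem \ref{main}]
The statement is local on $S$, so we may choose a proper surjective map $S'\to S$ from a manifold. Base change to $S'$ preserves flatness and does not change the fibers. By Propositions \ref{model} and \ref{abstract}, the preimage of $\Sigma^q_c$ in $S'$ is analytic. By Remmert's theorem, so is $\Sigma_c^q$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{values} and \ref{forms}]
Let $S$ be irreducible, and let $h_0=\inf h$. The set $\{h>h_0\}$ is the union of the proper analytic subsets $\Sigma^q_{h_0+1/n}$, and its complement is not empty by Baire's theorem.

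If $c_1<c_2<\cdots$ were values of $h$ on a compact set $K$, the sets $\Sigma^q_{c_n}\cap K$ would decrease strictly. But a decreasing sequence of analytic sets is stationary on compact sets. A set of real numbers with no infinite strictly increasing sequence is countable, and $S$ is a countable union of compact sets. This proves Corollary \ref{values}.

In Corollary \ref{forms}, the family is differentiably trivial, so the universal covering of $X$ induces that of each fiber. Take $\cF=(\Omega^p_{X/S})^{\otimes m}$. By assumption some $\Sigma^0_{1/n}$ is uncountable. Being analytic, it is the whole disc.
\end{proof}

\begin{example}\label{lamp}
The union of the proper jump loci need not be analytic, or even closed. Let $Y$ be the union of two copies of $\mathbb P^1$, glued at five points $x_0,\ldots,x_4\in\CC$. Its fundamental group is free of rank four. Let $\Gamma=(\mathbb Z/2)\wr\mathbb Z$, with lamp $a$ and shift $t$. Consider the covering of $Y$ with gluing elements
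$$(g_0,\ldots,g_4)=(1,\ t,\ t^{-1},\ at,\ (at)^{-1}).$$
The values of a cubic polynomial $y$ at the five points satisfy exactly one relation $\sum\kappa_iy(x_i)=0$, and all $\kappa_i$ are nonzero. For $s\in\CC^*$, let $L_s$ be the line bundle obtained from $\cO$ and $\cO(3)$ with gluing constants $\lambda_0=-s/\kappa_0$ and $\lambda_i=1/\kappa_i$ for $i\geq1$. An $L^2$ section is a vector $v\in\ell^2\Gamma$ together with an $\ell^2\Gamma$-valued cubic polynomial $y$ such that $y(x_i)=\lambda_ig_iv$. Therefore
$$h^0_{(2)}(\widetilde Y,L_s)=\dim\ker(g_1+g_2+g_3+g_4-s).$$
By the computation of Grigorchuk and \.Zuk \cite{gz}, this equals $1/(2^n-1)$ if $s=4\cos(k\pi/n)$ with $0<k<n$ coprime, and it is zero otherwise.
\end{example}

\section{Deformation of flat vector bundles}

In this section $X$ is a connected compact K\"ahler manifold of dimension $n$, and $\VV$ is unitary. Let $E\in\mathcal M$, with its flat unitary connection. Let $C$ be the cone of harmonic $\End E$-valued $(0,1)$-forms $\phi$ with $\phi\wedge\phi=0$. Nadel's theorem \cite{n} (see also \cite[Section 3]{w}) says that, for $\phi$ in a neighborhood of $0$ in $C$, the bundles $E_\phi=(E,\bar\partial+\phi)$ form a holomorphic family, which identifies the germ of $C$ at $0$ with the germ of $\mathcal M$ at $E$.

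Fix $p$. Write $\partial+\bar\partial$ for the flat connection on $E\otimes\VV$, and $\Delta$ for the $\bar\partial$-Laplacian. Locally these are the usual operators tensored with the identity of $W$. So elliptic regularity and the K\"ahler identities hold for them. Let $\cH^j$ be the module of harmonic $(p,j)$-forms with values in $E\otimes\VV$. Wedge product with $\phi$, followed by harmonic projection, defines maps $\phi:\cH^j\to\cH^{j+1}$ that are linear in $\phi$. We will see that they form a complex for $\phi\in C$.

For a complex $A$ of Hilbert modules, we write $h^j(A)$ for the dimension of the $j$-cocycles modulo the closure of the coboundaries.

\begin{prop}\label{germs}
For all $q$ and $c$, the sets
$$\{\phi\mid h^q(X,\Omega^p_X\otimes E_\phi;\VV)\geq c\}\quad\text{and}\quad\{\phi\mid h^q(\cH^\bullet,\phi)\geq c\}$$
are analytic near $0$ in $C$, and they have the same germ at $0$.
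\end{prop}

In finite rank, the two dimensions agree for all small $\phi$. This fails here, because the spectrum of $\Delta$ can accumulate at $0$. We will use Proposition \ref{abstract} in place of a spectral gap.

Call a bounded complex $A$ of Hilbert modules \textbf{Fredholm} if there is a morphism $\eta$ of degree $-1$ such that $P=1-(d\eta+\eta d)$ is $M$-compact. We need a form of the weakly exact sequence of Cheeger and Gromov \cite{cg}.

\begin{lemma}\label{les}
Let $0\to A'\to A\to A''\to0$ be an exact sequence of Fredholm complexes. If all $h^j(A')$ vanish, then $h^j(A)=h^j(A'')$ for all $j$. If all $h^j(A'')$ vanish, then $h^j(A)=h^j(A')$ for all $j$.
\end{lemma}

\begin{proof}
Let $Z$ and $B$ be the cocycles and coboundaries of a Fredholm complex in some degree, and let $h=\dim Z/\overline B$. We first show that $h$ is finite and that, for every $\varepsilon>0$, the module $B$ contains a closed submodule of codimension less than $h+\varepsilon$ in $Z$.

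Regard $d$ as a map to $Z$. Let $Z_\lambda\subset Z$ be the spectral subspace of $dd^*$ for $[0,\lambda)$. Its orthogonal complement lies in $B$. On $Z$ we have $1-P=d\eta$, and we write $P|_Z=F+R$, with $F$ of finite rank and $\|R\|<1/2$. For $x\in Z_\lambda$,
$$\|x-F^*x\|\leq(\|R\|+\|\eta\|\sqrt\lambda)\|x\|.$$
So $F^*$ is injective on $Z_\lambda$ for small $\lambda$, and $\dim Z_\lambda<\infty$. Hence $\dim Z_\lambda$ tends to $\dim\ker d^*=h$ as $\lambda\to0$, which proves the assertion.

Now let $Z_1/B_1\to Z_2/B_2\to Z_3/B_3$ be three consecutive terms of the long exact sequence, with dimensions $h_1,h_2,h_3$ in the above sense. It suffices to prove $h_2\leq h_1+h_3$. The two maps are induced by morphisms $u:Z_1\to Z_2$ and $v:Z_2\to Z_3$; for the connecting map, use the orthogonal splitting of $A\to A''$. Let $G$ be the orthogonal complement of $B_2$ in $Z_2$. Choose a closed submodule $B_3'\subset B_3$ of codimension less than $h_3+\varepsilon$ in $Z_3$. Then $G'=G\cap v^{-1}(B_3')$ has dimension at least $h_2-h_3-\varepsilon$. By exactness $G'\subset u(Z_1)+B_2$, so $G'$ lies in the image of $\pr_G\circ\,u$. This map vanishes on $\overline{B_1}$. Therefore $\dim G'\leq h_1$.
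\end{proof}

\begin{proof}[Proof of Proposition \ref{germs}]
Let $A^j$ be the Sobolev space of order $n-j$ of $(p,j)$-forms with values in $E\otimes\VV$. For $\phi\in C$, the differential $D_\phi=\bar\partial+\phi\wedge$ makes it a complex $A_\phi$ of Hilbert modules. We have
\begin{equation}\label{dolb}
h^q(A_\phi)=h^q(X,\Omega_X^p\otimes E_\phi;\VV).
\end{equation}
Indeed, the Dolbeault resolution stays exact after applying $\hot W$, so the complex of smooth forms computes the cohomology of $(\Omega^p_X\otimes E_\phi)(\VV)$ with its topology. The inclusion of this complex in $A_\phi$ is a continuous homotopy equivalence, with the heat operator of the $D_\phi$-Laplacian as a homotopy inverse.

Put $\eta=\bar\partial^*(1+\Delta)^{-1}$. Then
$$P_\phi=1-(D_\phi\eta+\eta D_\phi)=(1+\Delta)^{-1}-(\phi\wedge)\eta-\eta(\phi\wedge).$$
This operator is affine in $\phi$ and gains one derivative. By Rellich's lemma and a partition of unity, it is $M$-compact. So $A_\phi$ is Fredholm. Also $\cH^j=\ker(1-P_0)$ has finite dimension, by Lemma \ref{index}.

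As in \cite{dgms}, we use the $\partial$-closed forms. Let $K^j\subset A^j$ be the kernel of $\partial$, and let $I^j\subset K^j$ be the closure of the image under $\partial$ of the smooth forms. As $\varepsilon\downarrow0$, the operators $\Delta(\Delta+\varepsilon)^{-1}$ converge strongly to the identity minus the harmonic projection. On $K^j$ they equal $\partial\partial^*(\Delta+\varepsilon)^{-1}$. Hence $K^j=\cH^j\oplus I^j$.

The harmonic form $\phi$ is $\partial$-closed. So $\bar\partial$, $\bar\partial^*$ and $\phi\wedge$ all anticommute with $\partial$, while $\Delta$ commutes with it. Therefore $D_\phi$ and $\eta$ preserve $K$ and $I$, and we obtain exact sequences of Fredholm complexes
\begin{equation}\label{two}
0\to K_\phi\to A_\phi\to(A/K)_\phi\to0,\qquad0\to I_\phi\to K_\phi\to(\cH^\bullet,\phi)\to0.
\end{equation}
In each of these complexes $1-P_\phi$ maps cocycles to coboundaries. So Proposition \ref{abstract} shows that all their jump loci are analytic in $C$. In particular, this holds for the two sets in the statement.

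For $\phi=0$, the operators $\Delta(\Delta+\varepsilon)^{-1}$ are null-homotopic on $I$ and on $A/K$, by the homotopy $\bar\partial^*(\Delta+\varepsilon)^{-1}$. On both complexes they converge strongly to the identity. Hence $h^j(I_0)=h^j((A/K)_0)=0$ for all $j$.

Let $Y$ be an irreducible component, passing through $0$, of one of the two sets in the statement. For all $j$ and all integers $k\geq1$, the conditions $h^j(I_\phi)\geq1/k$ and $h^j((A/K)_\phi)\geq1/k$ define analytic subsets of $Y$ which do not contain $0$. They are nowhere dense in $Y$. By Baire's theorem, all $h^j(I_\phi)$ and $h^j((A/K)_\phi)$ vanish on a dense subset of $Y$. On this subset $h^q(A_\phi)=h^q(\cH^\bullet,\phi)$, by (\ref{two}) and Lemma \ref{les}. In view of (\ref{dolb}), a dense subset of $Y$ lies in the other set, which is closed. So $Y$ lies in both sets, and their germs at $0$ agree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
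The number $h^q(\cH^\bullet,\phi)$ does not change when $\phi$ is multiplied by a nonzero scalar. So the second set in Proposition \ref{germs} is a cone. Now let $c=h^q(X,\Omega^p_X\otimes E;\VV)=\dim\cH^q$. The number $h^q(\cH^\bullet,\phi)$ equals $c$ minus the ranks of the two maps
$$\cH^{q-1}\stackrel{\phi}{\longrightarrow}\cH^q\stackrel{\phi}{\longrightarrow}\cH^{q+1}.$$
It is at least $c$ if and only if both maps vanish, which is a linear condition on $\phi$. This proves (i).

For $r=1$ we have $C=H^1(X,\cO_X)$, and $\phi\mapsto E_\phi$ is a translate of the exponential map. By Theorem \ref{main}, applied to a Poincar\'e bundle, $\Sigma=\Sigma_c^{p,q}(\VV)\cap\Pic^0(X)$ is analytic. So it has finitely many irreducible components. Let $Y$ be one of them, and let $E\in Y$ be a smooth point of $\Sigma$. By (i), the germ of $Y$ at $E$ corresponds to a smooth cone, that is, to a linear subspace $V$. Then $Y$ is the smallest analytic set containing the translate of $\exp(V)$ by $E$, so $Y$ is stable under $\exp(V)$. The identity component of the stabilizer of $Y$ is therefore a subtorus of dimension at least $\dim_{\CC}V=\dim_{\CC}Y$, and $Y$ is a translate of it. This proves (ii).
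\end{proof}

\end{document}
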